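\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{mdframed}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\DD}{\mathbb D}
\newcommand{\TT}{\mathbb T}
\newcommand{\LL}{\mathbb L}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fs}{\mathfrak s}
\newcommand{\fc}{\mathfrak c}
\newcommand{\sB}{\mathsf B}
\newcommand{\LB}{\mathsf{LB}}
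\newcommand{\QG}{\mathsf{QG}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\rsa}{\rightsquigarrow}
\newcommand{\tr}{\triangleright}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Alt}{Alt}

\begin{document}

\title{Dequantization and classification of quantum groupoids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify quantum groupoids, that is, deformations of the enveloping bialgebroid of a Lie algebroid whose base algebra is a star product. The quantum groupoids with a given base algebra form a category equivalent to a category of formal Lie bialgebroids. When the base algebra varies, we obtain a bijection on equivalence classes. This extends the Etingof--Kazhdan dequantization theorem from Lie algebras to Lie algebroids.

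The proof encodes both structures by their actions up to homotopy on the base. It also gives a formality theorem for Lie bialgebroids, which we apply to Dirac structures and to Poisson actions.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

A geometric structure can often be replaced by an action up to homotopy. Brahic and Zambon \cite{BZ} do this for Lie algebroid extensions, representations up to homotopy and transitive Courant algebroids. Such a description can be transported along quasi-isomorphisms. We use this fact to pass between a commutative and a noncommutative base, and thereby determine the deformations of the enveloping bialgebroid $U(A)$ of a Lie algebroid $A\to M$. These deformations are the \emph{quantum groupoids} of Xu \cite{Xu}. The following is known about them.
\begin{enumerate}
\item When $M$ is a point they are the quantized enveloping algebras. Etingof and Kazhdan \cite{EK} proved that these form a category equivalent to that of Lie bialgebras over $\RR[[\hbar]]$. In particular each of them can be \emph{dequantized}: it is determined, to all orders in $\hbar$, by classical data.
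\item When $A=TM$, every star product on $M$ gives a quantum groupoid \cite{Xu}. Kontsevich \cite{Ko} classified star products by formal Poisson structures.
\item In general, the first order term of a quantum groupoid is a Lie bialgebroid, called its classical limit \cite{Xu}. The classical limit carries no information about the higher order terms.
\end{enumerate}
Halbout \cite[\S7]{Ha} records as a conjecture that the quantization--dequantization theorem in (1) has an analogue for Lie bialgebroids, and observes that a formality theorem should follow from it. We prove both statements.

\subsection*{The main construction}
A \emph{formal Lie bialgebroid} is a Lie bialgebroid whose structure maps are power series in $\hbar$. We view it as a dg Gerstenhaber algebra $G=\Gamma(\wedge A)[[\hbar]]$. It induces a formal Poisson structure $\pi$ on $M$, and it acts on $M$ in the sense that the anchor is a morphism
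\[
G\longrightarrow \cT_\pi:=\bigl(\Gamma(\wedge TM)[[\hbar]],[\pi,\cdot\,]\bigr).
\]
A quantum groupoid $\cH$ acts on its base algebra $S$. This action is a morphism
\[
C(\cH):=\bigoplus_{n\ge0}\cH^{\otimes_S n}\longrightarrow \cD(S)
\]
to the Hochschild complex of $S$. The formality theorem attaches to $\pi$ a star product $S_\pi$, and identifies $\cT_\pi$ with $\cD(S_\pi)$ up to homotopy. We show that the objects which act can be identified too. Our main result, Thm.~\ref{thm:main}, is the following.

\begin{thm*}
Let $M$ be a connected manifold.
\begin{enumerate}
\item For every formal Poisson structure $\pi$ on $M$ there is an equivalence of categories $Q$, preserving classical limits, between
\begin{itemize}
\item formal Lie bialgebroids that induce $\pi$,
\item quantum groupoids with base algebra $S_\pi$.
\end{itemize}
\item These functors give a bijection between the equivalence classes of all formal Lie bialgebroids over $M$ and those of all quantum groupoids over $M$.
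\item For every formal Lie bialgebroid $G$ there is a $G_\infty$-quasi-isomorphism $G\rsa C(QG)$.
\end{enumerate}
\end{thm*}

Formality only produces structures up to homotopy, so the work lies in recovering strict ones on both sides. On the quantum side we rebuild a bialgebroid from matrix valued Maurer--Cartan elements. On the classical side we prove a rigidity statement, Prop.~\ref{prop:strict}, which removes all higher operations. The action on the base is essential for the latter. It cancels the Harrison cohomology of $C^\infty(M)$, and also the ternary bracket that a quasi-Lie bialgebroid would have.

We assume throughout that the product of the base algebra is bidifferential. No locality is required of the other structure maps. As in \cite{Xu}, an antipode is not part of the definition.

\subsection*{Classes of examples}
The second part of the paper draws three consequences.
\begin{itemize}
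\item[a)] The quantizations of a Lie bialgebroid are parametrized by its formal deformations (\S\ref{sec:ex}). For a foliation this gives a geometric list of all quantum groupoids. Since the constant deformation is always available, Xu's existence conjecture \cite[\S6]{Xu} follows as well.
\item[b)] The twists of a quantum groupoid correspond to formal Dirac structures in the double of its dequantization (\S\ref{sec:dirac}).
\item[c)] A quantum groupoid and its dequantization have the same actions up to homotopy (\S\ref{sec:actions}).
\end{itemize}

\medskip
\noindent{\bf Comparison with the literature:}
Triangular Lie bialgebroids were quantized by Xu \cite{Xu} in the regular case and by Calaque \cite{Ca} in general. Part (3) of the theorem is known when the cobracket vanishes \cite{Ca,CV}, and its $L_\infty$-version is known for Lie bialgebras \cite{Ha}. Morand \cite{Mo} found a potential obstruction to quantizing Lie bialgebroids by universal graph formulae. We do not produce such formulae: our construction starts from a formality morphism for the given manifold.

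The idea of combining the formality of the little disks operad with a bar construction is due to Tamarkin \cite{Ta2}, who used it over a point. Ginot and Yalin \cite{GY} compared the deformations of bialgebras with those of $E_2$-algebras. Treating the map to $\cT_\pi$ as part of the structure is suggested by Safronov's description of Lie bialgebroids in shifted Poisson geometry \cite{Sa}. Lemma~\ref{lem:product} is a Tannakian argument, compare \cite{Hai}, and Prop.~\ref{prop:iso} uses the fibre products of Schlessinger \cite{Sc}. The degree count in Lemma~\ref{lem:vanish} is a relative version of those in \cite{Hi,DTT}. The main external input is the $G_\infty$-formality theorem with its compatibility with twisting, which is stated as Thm.~\ref{thm:formality}.

\part{The main construction}

In \S\ref{sec:def} we define the objects to be compared. In \S\ref{sec:main} we prove the main theorem. Brace algebras and $G_\infty$-algebras are reviewed in Appendix~\ref{app}.

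\section{Formal Lie bialgebroids and quantum groupoids}\label{sec:def}

Let $M$ be a connected manifold, $R=C^\infty(M)$ and $K=\RR[[\hbar]]$. A \emph{coefficient ring} $\Lambda$ is either $K$ or a finite dimensional local commutative $K$-algebra with residue field $\RR$. We denote its maximal ideal by $\fm$. When no coefficient ring is mentioned, it is $K$.

Our $\Lambda$-modules are topologically free, i.e.\ of the form $V\widehat\otimes\Lambda$. Sums, tensor products and spans are completed $\fm$-adically in each degree, and ``free'' and ``projective'' are meant in the completed sense. We write $\ov X=X/\fm X$ and $R_\Lambda=R\otimes\Lambda$. A chain map is called a \emph{quasi-isomorphism} if its reduction is one.

By the perturbation lemma, every complex $X$ is the direct sum of a contractible complex and of $H^\bullet(\ov X)\otimes\Lambda$, the latter with a differential that vanishes modulo $\fm$. Hence quasi-isomorphisms are homotopy equivalences. Further, if $H^\bullet(\ov X)$ is concentrated in degree zero, then so is $H^\bullet(X)$, and it is free and commutes with change of coefficients.

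\begin{defi}\label{def:lb}
A \emph{formal Lie bialgebroid} over $\Lambda$ is the exterior algebra $G=\wedge_{R_\Lambda}L$ of a finitely generated projective $R_\Lambda$-module, with a $\Lambda$-linear bracket and differential $d$ that make it a dg Gerstenhaber algebra, such that $d\equiv0$ modulo $\fm$. A \emph{morphism} is a morphism of dg Gerstenhaber algebras that is the identity on $R_\Lambda$.
\end{defi}

Thus $\ov G=\Gamma(\wedge A)$ for a Lie algebroid $A$, and $G\cong\ov G\otimes\Lambda$ as a graded algebra. For $\Lambda=K$ we write $d=-\hbar\delta$. Then $(A,\ov\delta)$ is a Lie bialgebroid \cite{MX,KS}, the \emph{classical limit} of $G$.

Let $\cT=\Gamma(\wedge TM)$. A \emph{formal Poisson structure} is an element $\pi\in\hbar\cT^2[[\hbar]]$ with $[\pi,\pi]=0$. It defines a formal Lie bialgebroid $\cT_\pi=(\cT[[\hbar]],[\pi,\cdot\,])$. Every $G$ over $K$ induces a unique $\pi$ such that the anchor is a morphism\footnote{Define $\pi$ by $[\pi,a]=\rho(da)$ for functions $a$. It is skew-symmetric because $d[a,a']=0$. The map $\rho\circ d-[\pi,\rho(\cdot)]$ is a derivation of the product and of the bracket and it kills functions, so it vanishes. Then $d^2=0$ gives $[\pi,\pi]=0$.} $\rho\colon G\to\cT_\pi$. We denote by $\LB_\pi(\Lambda)$ the category of those $G$ over $\Lambda$ whose anchor is a morphism to $\cT_\pi\otimes_K\Lambda$, and we put $\LB_\pi=\LB_\pi(K)$.

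A \emph{star product} is an associative $\Lambda$-algebra $S$ with underlying module $R_\Lambda$, whose product is given by bidifferential operators and reduces to that of $R$. It automatically has a unit. A \emph{bialgebroid} over $S$ is a unital $\Lambda$-algebra $\cH$ with the following data:
\begin{itemize}
\item a homomorphism $\alpha\colon S\to\cH$ and an antihomomorphism $\beta\colon S\to\cH$ with commuting images, which make $\cH$ a bimodule by $a\cdot h\cdot a'=\alpha(a)\beta(a')h$,
\item a coproduct $\Delta\colon\cH\to\cH\otimes_S\cH$ and a counit $\ve\colon\cH\to S$, which make this bimodule a coring.
\end{itemize}
One requires that $\sum h_{(1)}\beta(a)\otimes h_{(2)}=\sum h_{(1)}\otimes h_{(2)}\alpha(a)$, that $\Delta$ be unital and multiplicative, that $\ve(1)=1$, and that $\ve(hh')=\ve(h\,\alpha(\ve h'))=\ve(h\,\beta(\ve h'))$. Then $\cH$ acts on $S$ by $h(a)=\ve(h\alpha(a))$.

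The enveloping algebra $U(A)$ is a bialgebroid over $R$. By the Poincar\'e--Birkhoff--Witt (PBW) theorem \cite{Ri} it is projective over $R$, and its primitive elements are the sections of $A$. The same holds for the enveloping algebra $U(L)$ of a projective Lie--Rinehart algebra $L$ over $R_\Lambda$. So the functor $L\mapsto U(L)$ is fully faithful.

\begin{defi}
A \emph{quantum groupoid} over a star product $S$ is a bialgebroid $\cH$ over $S$ such that $\ov\cH\cong U(A)$ for some Lie algebroid $A\to M$. We denote by $\QG(S)$ the category of these, with the morphisms of bialgebroids covering $\id_S$.
\end{defi}

The \emph{classical limit} of $\cH$ is the Lie bialgebroid $(A,\delta)$ given by \cite{Xu}
\begin{equation}\label{eq:limit}
\delta a\equiv\hbar^{-1}\bigl(\alpha(a)-\beta(a)\bigr),\qquad
\delta\xi\equiv\Alt\,\hbar^{-1}\bigl(\Delta x-x\otimes1-1\otimes x\bigr)\pmod\hbar .
\end{equation}
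Here $x\in\cH$ lifts $\xi\in\Gamma(A)$, $\Alt(u\otimes v)=u\otimes v-v\otimes u$, and $\eta\wedge\zeta=\Alt(\eta\otimes\zeta)$. These formulae only involve $\cH/\hbar^2$. They therefore also make sense over $\DD=\RR[z]/(z^2)$, with $z$ in place of $\hbar$.

\begin{defi}
An \emph{equivalence} of formal Lie bialgebroids is a $K$-linear isomorphism of dg Gerstenhaber algebras whose reduction is the identity on $R$. An \emph{equivalence} of quantum groupoids is a $K$-linear isomorphism of bialgebroids covering an isomorphism $S\to S'$ whose reduction is the identity.
\end{defi}

We compare the two kinds of objects through a third one. Let $\cD(S)$ be the brace algebra of polydifferential Hochschild cochains of $S$.

\begin{defi}
A \emph{Koszul algebra} over $S$ is a brace algebra $B$ with a morphism $\phi\colon B\to\cD(S)$, such that $\phi$ identifies $H^0(\ov B)$ with $R$ and $H^\bullet(\ov B)$ is the exterior algebra of a finitely generated projective $R$-module $H^1(\ov B)$. Morphisms are required to commute with $\phi$.
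\end{defi}

For any bialgebroid, the modules $C^n(\cH)=\cH^{\otimes_Sn}$, with $C^0(\cH)=S$, form an operad with multiplication $1\otimes1$ \cite{Kw}. Hence $C(\cH)$ is a brace algebra. Denote its product by $\smile$. With the signs of Appendix~\ref{app} we have, for $a\in S$ and $h,h'\in\cH$,
\begin{equation}\label{eq:CH}
\begin{gathered}
da=\beta(a)-\alpha(a),\qquad dh=\Delta h-h\otimes1-1\otimes h,\qquad h\{a\}=h(a),\\
h\{h'\}=hh',\qquad a\smile h=\alpha(a)h,\qquad h\smile a=\beta(a)h,\qquad h\smile h'=-h\otimes h'.
\end{gathered}
\end{equation}

\begin{lemma}\label{lem:CH}
Let $\cH$ be a quantum groupoid over $S$, with $\Lambda=K$ and $\ov\cH=U(A)$. The formula
\[
\chi(h_1\otimes\dots\otimes h_n)(a_1,\dots,a_n)=h_1(a_1)\cdots h_n(a_n)
\]
makes $C(\cH)$ a Koszul algebra over $S$. The cohomology of its reduction is the Gerstenhaber algebra $\Gamma(\wedge A)$.
\end{lemma}
\begin{proof}
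Since $U(A)$ is projective over $R$, the bimodule $\cH$ is projective on each side. So $C(\cH)$ is free over $K$ with reduction $C(U(A))$. The cohomology of the latter is $\Gamma(\wedge A)$, by the Hochschild--Kostant--Rosenberg theorem of \cite{Ca}. The identity $h(aa')=\sum h_{(1)}(a)h_{(2)}(a')$ shows that $\chi$ is a morphism of operads with multiplication.

It remains to show that $\chi$ takes polydifferential values. Let $h_n\colon R\to R$ be the coefficient of $\hbar^n$ in the action of $h$. We prove by induction on $n$ that $h_n$ is a differential operator for all $h$. By the inductive hypothesis this property depends only on $\ov h$, and we make a second induction on the PBW degree of $\ov h$. The property holds for $h=\alpha(a)$, so we may assume $\ve(\ov h)=0$. Then $\Delta h-h\otimes1-1\otimes h$ is, modulo $\hbar$, a sum of tensors of elements of lower degree. Therefore
\[
h_n(aa')-h_n(a)a'-a\,h_n(a'),
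\]
with pointwise products, is bidifferential. If $a'$ vanishes near a point, choose $a$ vanishing near that point with $aa'=a'$. It follows that $h_n(a')$ vanishes there. Thus $h_n$ is local, and it is a differential operator by Peetre's theorem.
\end{proof}

\section{The main theorem}\label{sec:main}

The proof has four parts. Part I attaches a quantum groupoid to each Koszul algebra. Part II defines $Q$ and shows that it loses no information. Part III dequantizes objects and morphisms. Part IV lets the base algebra vary. The theorem is stated in \S\ref{sub:statement}.

\subsection{Part I of the proof: reconstruction}

\begin{prop}\label{prop:J}
There is a functor $J$ from Koszul algebras over $S$ to $\QG(S)$ with the following properties.
\begin{itemize}
\item[i)] It commutes with change of coefficients and turns quasi-isomorphisms into isomorphisms.
\item[ii)] If $S$ is the commutative algebra $R_\Lambda$ and $H^\bullet(B)\to H^\bullet(\ov B)$ is onto, then $J(B)\cong U(H^1(B))$ naturally in $B$. In particular $\ov{J(B)}\cong U(H^1(\ov B))$ for every $B$.
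\item[iii)] For $\Lambda=\DD$, the operator \eqref{eq:limit} of $J(B)$ is minus the Bockstein operator of $B$.
\item[iv)] For $\Lambda=K$ we have $J(C(\cH))\cong\cH$ naturally in $\cH$.
\end{itemize}
\end{prop}

Fix a Koszul algebra $(B,\phi)$ and put $\ell=H^1(\ov B)$. Let $(\TT,b,*)$ be the bar construction of $B$, a dg bialgebra. Let $\iota\colon B\to S$ be equal to $\phi$ in degree zero and to zero in the other degrees. It is a morphism of dg algebras. The two-sided bar construction $\cB=S\otimes\TT\otimes S$ has the $S$-bilinear differential
\[
\mathbf b[x_1|\cdots|x_n]=b[x_1|\cdots|x_n]-\iota(x_1)[x_2|\cdots|x_n]+(-1)^{e}[x_1|\cdots|x_{n-1}]\iota(x_n),
\]
where $e=\sum_{i<n}(|x_i|-1)$. Deconcatenation and the counit $a[\,]a'\mapsto aa'$ make it a dg coring over $S$.

Filter $\ov\cB$ by the length of words. The second page of the spectral sequence is $\Tor^{\wedge\ell}(R,R)$. By the Koszul resolution, $\Tor_n$ is the module of symmetric tensors in $\ell^{\otimes_Rn}$, and it lies in total degree zero. So the cohomology of $\cB$ is concentrated in degree zero, and we define
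\[
J=J(B):=H^0(\cB).
\]
Taking leading terms gives an isomorphism
\begin{equation}\label{eq:grJ}
\gr_n\ov J\cong\{\text{symmetric tensors in }\ell^{\otimes_Rn}\}.
\end{equation}
In particular $J$ is projective over $S$ on each side. The K\"unneth formula gives $H^0(\cB\otimes_S\cB)=J\otimes_SJ$, so $J$ is a coring. We set $1=[\,]$, $\alpha(a)=a[\,]$ and $\beta(a)=[\,]a$.

To define the product of $J$ we use Maurer--Cartan elements, in the form of twisted complexes \cite{BK}. All matrices below have finitely many nonzero entries in each column modulo each power of $\fm$.

\begin{defi}
A \emph{twisted complex} $X$ consists of an index set, a height function $\mathrm{ht}$ from it to $\NN$, and a matrix $\tau$ with entries in $B^1$, such that $d\tau+\tau\tau=0$ and such that $\tau_{ij}\in\fm B$ unless $\mathrm{ht}(i)<\mathrm{ht}(j)$.
\end{defi}

Let $E_X$ be the free right $S$-module on symbols $v_i$. For $a\in S$ put
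\[
a\tr v_j=\sum_iv_i\,a_{ij},\qquad a_{ij}:=\delta_{ij}a+\phi(\tau_{ij})(a).
\]
By \eqref{eq:hoch}, the Maurer--Cartan equation says that $a\mapsto(a_{ij})$ is multiplicative. The image of $1$ is an idempotent which is unitriangular modulo $\fm$, so it is the identity. Thus $E_X$ is a bimodule.

For two twisted complexes let $\Hom(X,X')$ be the complex of matrices with entries in $B$, with differential $f\mapsto df+\tau'f-(-1)^{|f|}f\tau$. If $f$ is a cocycle of degree zero, then $\iota(f)\colon E_X\to E_{X'}$ is a map of bimodules, again by \eqref{eq:hoch}. We call such maps \emph{admissible}. They are closed under composition.

Consider the following matrices with entries in $\TT$, in which matrices are multiplied and entries are concatenated:
\[
\Xi^X=\sum[\tau|\cdots|\tau],\qquad \Xi^f=\sum[\tau'|\cdots|\tau'|f|\tau|\cdots|\tau].
\]
The sums run over all lengths. They converge: modulo $\fm^r$, a contributing chain of indices has fewer than $r$ steps along $\tau$ or $\tau'$ that fail to lower the height, so each column involves finitely many chains. In matrix notation,
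\begin{equation}\label{eq:Xi}
\Delta\Xi^X=\Xi^X\otimes\Xi^X,\qquad\Delta\Xi^f=\Xi^{X'}\otimes\Xi^f+\Xi^f\otimes\Xi^X .
\end{equation}
Conversely, since $\TT$ is cofree, a matrix which satisfies the first identity and whose counit is the identity matrix has the form $\sum[\tau|\cdots|\tau]$, where $\tau$ is its component of length one. It is killed by $b$ exactly when $d\tau+\tau\tau=0$. Likewise, a solution of the second identity has the form $\Xi^f$, and it is killed by $b$ exactly when $f$ is a cocycle.

Let $t_{ij}=t^X_{ij}\in J$ be the class of $\Xi^X_{ij}$. Then $\varrho(v_j)=\sum_iv_i\otimes t_{ij}$ makes $E_X$ a right $J$-comodule. Since $\mathbf b\,\Xi^f=\Xi^{X'}\iota(f)-\iota(f)\,\Xi^X$, admissible maps are comodule maps.

\begin{lemma}\label{lem:tensor}
There is an associative operation $\boxtimes$ on twisted complexes such that
\[
\Xi^{X\boxtimes Y}_{ik,jl}=\Xi^Y_{kl}*\Xi^X_{ij}\qquad\text{and}\qquad E_{X\boxtimes Y}=E_X\otimes_SE_Y\ \text{ as bimodules.}
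\]
Its unit is the twisted complex with one index and $\tau=0$, whose bimodule is $S$. If a map $u$ is admissible, then so are $u\otimes\id$ and $\id\otimes u$.
\end{lemma}
\begin{proof}
Let $\tau,\sigma$ be the matrices of $X,Y$. Take the product of the index sets and add the heights. As $\TT$ is a dg bialgebra, the matrix $\Xi^Y_{kl}*\Xi^X_{ij}$ satisfies the first identity in \eqref{eq:Xi} and is killed by $b$. So it comes from a twisted complex, with matrix
\begin{equation}\label{eq:tautensor}
\tau_{ij}\delta_{kl}+\delta_{ij}\sigma_{kl}+\sigma_{kl}\{\tau_{ij}\}+\sum_m\sigma_{kl}\{\tau_{im},\tau_{mj}\}+\cdots
\end{equation}
Associativity and the unit property follow from those of $*$. A Hochschild $1$-cochain admits only one insertion, so $\phi$ kills all terms of \eqref{eq:tautensor} after the third. Hence $a$ acts on $E_{X\boxtimes Y}$ by the matrix $(a_{ij})_{kl}$. This is also its matrix on $E_X\otimes_SE_Y$ in the basis $v_j\otimes v_l$.

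Let $f\in\Hom(X,X')$ and $g\in\Hom(Y,Y')$ be cocycles of degree zero. The matrices $\Xi^Y_{kl}*\Xi^f_{ij}$ and $\Xi^g_{kl}*\Xi^X_{ij}$ satisfy the second identity in \eqref{eq:Xi} and are killed by $b$, so they come from cocycles. Counting insertions as before, the images of these cocycles under $\iota$ are $(\iota f_{ij})_{kl}$ and $\delta_{ij}\,\iota g_{kl}$. These are the matrices of $\iota(f)\otimes\id$ and $\id\otimes\iota(g)$.
\end{proof}

\begin{lemma}\label{lem:cofree}
There is a twisted complex $W$ such that $E_W\cong J^{(\NN)}$ as comodules and every comodule map $E_X\to E_W$ is admissible. The elements $t^W_{ij}\cdot a$, for $a\in S$, span $J$.
\end{lemma}
\begin{proof}
We first work over $\ov B$. If $P$ is the module of sections of a nonzero vector bundle, then a finite sum of copies of $P$ has $R$ as a direct summand, so $P^{(\NN)}$ is free by Eilenberg's swindle. Choose a basis of $(\Sym^n\ell)^{(\NN)}$, the standard one for $n=0$. Give its elements height $n$, and let $V_n$ be its real span. Let $\kappa\colon\Sym^n\ell\to\Sym^{n-1}\ell\otimes_R\ell$ be the Koszul differential.

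We construct the columns of $\tau$ by induction on the height, in such a way that the entries lowering the height by one represent $\kappa$. Assume this is done up to height $n$, and filter $Z_n=(V_{\le n}\otimes\ov B,\,d+\tau)$ by height. The first page is a sum of copies of the truncated Koszul complex $\Sym^{\le n}\ell\otimes_R\wedge\ell$. The second page consists of $R^{(\NN)}$ in height and degree zero, and of $\ker\kappa$ in height $n$ and positive degrees. There is no room for further differentials. So for each basis element $v\in V_{n+1}$ there is a $1$-cocycle of $Z_n$ with leading term $\kappa(v)$, and we take it as the column of $v$. The cocycle condition is the Maurer--Cartan equation for this column. We obtain a twisted complex $\ov W$ over $\ov B$. The complex $Z=\bigcup Z_n$ has cohomology $R^{(\NN)}$, in degree zero.

Let $p\colon E_{\ov W}\to R^{(\NN)}$ be the projection to height zero. For any twisted complex $X$ over $\ov B$, consider the chain map
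\begin{equation}\label{eq:univ}
\Hom(X,\ov W)\to\Hom_R(E_X,R^{(\NN)}),\qquad f\mapsto p\circ\iota(f),
\end{equation}
whose target consists of right linear maps and lies in degree zero. Restricting to the columns of height at most $n$ presents both sides as limits of towers of surjections. On the successive kernels, \eqref{eq:univ} is a product of copies of the quasi-isomorphism $Z\to R^{(\NN)}$. Hence \eqref{eq:univ} is a quasi-isomorphism.

In particular $H^2\Hom(\ov W,\ov W)=0$. So $\tau$ lifts, order by order in $\fm$, to a twisted complex $W$ over $B$. The analogue of \eqref{eq:univ} over $\Lambda$ is a quasi-isomorphism, because its reduction is. Therefore every right linear map $E_X\to S^{(\NN)}$ has the form $p\circ u$ with $u$ admissible.

Finally consider the comodule map $(p\otimes\id)\varrho\colon E_W\to J^{(\NN)}$, whose composite with $\ve$ is $p$. It sends $v_j$ to the family of those $t_{ij}$ with $\mathrm{ht}(i)=0$. Modulo $\fm$ it sends height $n$ to length at most $n$, and its leading term is the symmetrization $\kappa^n\colon\Sym^n\ell\to\ell^{\otimes_Rn}$. By \eqref{eq:grJ} it is an isomorphism. A comodule map into $J^{(\NN)}$ is determined by its composite with $\ve$, and the lemma follows.
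\end{proof}

\begin{lemma}\label{lem:product}
There is a unique product that makes $(J,\alpha,\beta,\Delta,\ve)$ a bialgebroid and satisfies, for all twisted complexes,
\begin{equation}\label{eq:tt}
t^Y_{kl}\,t^X_{ij}=t^{X\boxtimes Y}_{ik,jl},\qquad t_{ij}\,\beta(a)=\sum_k\beta(a_{kj})\,t_{ik}.
\end{equation}
\end{lemma}
\begin{proof}
Uniqueness holds because the elements $t_{ij}\cdot a=\beta(a)t_{ij}$ span $J$.

For existence, call a bimodule admissible if it is some $E_X$ or the image of an admissible idempotent. Call a map between two of these admissible if it is the restriction of an admissible map. Admissible bimodules are comodules. By Lemma~\ref{lem:tensor}, admissible bimodules and maps are closed under the tensor product of bimodules, which we now also write $\boxtimes$.

By Lemma~\ref{lem:cofree}, the first summand $J$ of $E_W$ is admissible. Its right action is that of the coring, while its left action $\tr$ is new. The same lemma gives:
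\begin{itemize}
\item[$(\ast)$] If $E$ is admissible and $\lambda\colon E\to S$ is right linear, then $\widehat\lambda=(\lambda\otimes\id)\varrho$ is the unique admissible map $E\to J$ with $\ve\widehat\lambda=\lambda$.
\end{itemize}
For instance $\beta\colon S\to J$ is admissible, so $a\tr1=1\cdot a$. The map $x\mapsto a\cdot x$ is admissible too, so it commutes with $\tr$.

Use $(\ast)$ to define an admissible map $J\boxtimes J\to J$, written $x\boxtimes y\mapsto yx$, by
\begin{equation}\label{eq:counit}
\ve(yx)=\ve(\ve(x)\tr y).
\end{equation}
The expressions $w(yx)$ and $(wy)x$ are admissible functions of $x\boxtimes y\boxtimes w$. Both have counit $\ve(\ve(\ve(x)\tr y)\tr w)$, because the product commutes with $\tr$. So they are equal by $(\ast)$. In the same way one gets $1x=x=x1$ and $(a\cdot y)x=a\cdot(yx)$. Since the product is balanced and right linear, it follows that
\[
\alpha(a)x=a\cdot x,\qquad\beta(a)x=x\cdot a,\qquad x\beta(a)=a\tr x .
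\]
Thus $\alpha$ is a homomorphism, $\beta$ is an antihomomorphism, their images commute, and they induce the bimodule structure of the coring. Equation \eqref{eq:counit} now reads $\ve(yx)=\ve(y\beta(\ve x))$. Taking $x=\alpha(a)$ gives $\ve(y\alpha(a))=\ve(y\beta(a))$. These are the counit axioms.

Let $v^i\colon E_X\to S$ be the coordinate functionals, so that $\widehat{v^i}(v_j)=t_{ij}$. The admissible map $x\boxtimes y\mapsto\widehat{v^k}(y)\,\widehat{v^i}(x)$ on $E_{X\boxtimes Y}$ has counit $v^{ik}$. This gives the first identity in \eqref{eq:tt}. The second one says that $\widehat{v^i}$ commutes with $\tr$. Next, the admissible map $x\mapsto\widehat{v^i}(x)\alpha(a)$ on $S\boxtimes E_X=E_X$ has counit $x\mapsto v^i(a\tr x)$. Hence $t_{ij}\alpha(a)=\sum_k\alpha(a_{ik})t_{kj}$, and therefore
\[
\sum_kt_{ik}\beta(a)\otimes t_{kj}=\sum_{k,m}t_{im}\otimes\alpha(a_{mk})t_{kj}=\sum_mt_{im}\otimes t_{mj}\alpha(a).
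\]
This is the first axiom for $\Delta$, checked on the $t_{ij}$ and hence on all of $J$.

Finally we check $\Delta(yx)=\Delta(y)\Delta(x)$. It holds for $y=\beta(a)$ because $\Delta$ is right linear. For $y=t^Y_{kl}$ and $x=t^X_{ij}$ it follows from the first identity in \eqref{eq:tt}. For $y=t_{ij}$ and $x=\beta(a)$ the second identity gives
\[
\Delta(t_{ij}\beta(a))=\sum_{k,m}t_{im}\otimes\beta(a_{kj})t_{mk}=\sum_mt_{im}\otimes t_{mj}\beta(a).
\]
By \eqref{eq:tt} these three cases imply multiplicativity on the spanning set.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop:J}]
i) Morphisms of Koszul algebras and changes of coefficients take twisted complexes to twisted complexes, and they preserve $\boxtimes$, $a_{ij}$ and $t_{ij}$. By \eqref{eq:tt} the induced maps of corings are multiplicative. A quasi-isomorphism induces an isomorphism on \eqref{eq:grJ}, hence on $J$.

ii) Here $H^\bullet(B)$ is free with reduction $H^\bullet(\ov B)$. So $H^0(B)=S$, and $L=H^1(B)$ is a projective Lie--Rinehart algebra over $S$. For $y\in B^0$, the formula for $\mathbf b[y]$ gives
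\begin{equation}\label{eq:dy}
[dy]=\beta(\iota y)-\alpha(\iota y)\quad\text{in }J.
\end{equation}
Taking $y$ closed shows $\alpha=\beta$. Then \eqref{eq:dy} shows that $\xi\mapsto[\xi]$ is well defined on $L$. This map is $S$-linear, since $\mathbf b[y|\xi]=[y\xi]-\iota(y)[\xi]$ for cocycles $y,\xi$. Its values are primitive.

The element $[\xi]$ is the coefficient $t_{01}$ of the twisted complex with two indices and $\tau_{01}=\xi$. So \eqref{eq:tt} gives
\[
[\xi]\beta(a)=\beta(a)[\xi]+\beta\bigl(\phi(\xi)(a)\bigr),\qquad[\xi_1]\cdots[\xi_n]=[\xi_1]*\cdots*[\xi_n].
\]
Since $[\xi]*[\eta]=[\xi|\eta]+[\eta|\xi]+[\xi\{\eta\}]$, the map $\xi\mapsto[\xi]$ takes brackets to commutators. It therefore extends to a morphism of bialgebroids $U(L)\to J$. The leading term of $[\xi_1]*\cdots*[\xi_n]$ is the symmetrization. By \eqref{eq:grJ} and PBW, the morphism is bijective. Applied to $\ov B$, this shows that $J(B)$ is always a quantum groupoid.

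iii) On functions this is \eqref{eq:dy}. Let $\xi\in\ell$ have Bockstein $\sum\eta_r\wedge\zeta_r$. Represent the classes by cocycles of $\ov B$. We can then lift $\xi$ to $\widetilde\xi\in B^1$ with $d\widetilde\xi=z\sum\eta_r\zeta_r$. The element $x=[\widetilde\xi]-z\sum[\eta_r|\zeta_r]$ of $\cB$ is closed, and
\[
\Delta x-x\otimes1-1\otimes x=-z\sum[\eta_r]\otimes[\zeta_r].
\]

iv) Let $B=C(\cH)$. Define a bimodule map $\nu\colon\cB^0\to\cH$ by $[\,]\mapsto1$, by $[h]\mapsto h$, and by zero on longer words. By \eqref{eq:CH} it kills $\mathbf b[a]$, $\mathbf b[a|h]$ and $\mathbf b[h|a]$, so it descends to $J$. It sends $t_{ij}$ to $u_{ij}=\delta_{ij}+\tau_{ij}$.

The Maurer--Cartan equation says that $\Delta u_{ij}=\sum_ku_{ik}\otimes u_{kj}$. We have $u_{ij}(a)=a_{ij}$, and in particular $\ve(u_{ij})=\delta_{ij}$. So $\nu$ is a map of corings. The $u_{ij}$ satisfy the first identity in \eqref{eq:tt} by \eqref{eq:tautensor}. They satisfy the second one because $h\beta(a)=\sum\beta(h_{(2)}(a))h_{(1)}$ in any bialgebroid. So $\nu$ is multiplicative. Its reduction is an endomorphism of $U(A)$ that fixes $R$ and $\Gamma(A)$. Hence $\nu$ is an isomorphism, and it is natural by construction.
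\end{proof}

We will also need to know that $J$ is invariant under homotopies of the structure map.

\begin{lemma}\label{lem:homotopy}
Let $B'$ be a Koszul algebra over $S$, for instance $\cD(S)$. Let $\phi_0,\phi_1\colon B\to B'$ be the endpoints of a morphism of brace algebras $h\colon B\to B'\otimes\Omega$, and assume that $(B,\phi_0)$ is Koszul. Then so is $(B,\phi_1)$, and there is an isomorphism $J(B,\phi_0)\cong J(B,\phi_1)$ which commutes with the maps to $J(B')$ and is natural in $(B,h)$.
\end{lemma}
\begin{proof}
Let $P=\{(x,\omega)\in B\times(B'\otimes\Omega):\phi_0(x)=\omega(0)\}$, and map it to $B'$ by $(x,\omega)\mapsto\omega(1)$. Then $(\id,\phi_0)\colon(B,\phi_0)\to P$ and $(\id,h)\colon(B,\phi_1)\to P$ are quasi-isomorphisms over $B'$. Apply Prop.~\ref{prop:J}~i).
\end{proof}

\subsection{Part II of the proof: quantization}

Fix the data of Thm.~\ref{thm:formality}. For each formal Poisson structure $\pi$ they provide a star product $S_\pi$ and a quasi-isomorphism $\Psi_\pi\colon\cT_\pi\rsa\cD(S_\pi)$.

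Let $G\in\LB_\pi(\Lambda)$, and let $\sB(G)$ be its rectification, see \S\ref{app:formality}. The $\infty$-morphism $\Psi_\pi\circ\rho$ corresponds to a morphism of brace algebras $\sB(G)\to\cD(S_\pi)\otimes_K\Lambda$. The reduction of $\sB(G)$ has cohomology $\ov G$, so $\sB(G)$ is Koszul. We define
\[
Q(G):=J(\sB(G))\in\QG(S_\pi\otimes_K\Lambda).
\]
This is a functor, and it commutes with change of coefficients.

\begin{prop}\label{prop:iso}
The functor $Q\colon\LB_\pi\to\QG(S_\pi)$ preserves classical limits and is faithful. Every isomorphism $QG\to QG'$ is the image of an isomorphism $G\to G'$.
\end{prop}
\begin{proof}
The linear part of $G\rsa\sB(G)$ is a quasi-isomorphism of complexes, so it identifies the Bockstein operators. The first claim follows from Prop.~\ref{prop:J} ii) and iii).

Make $\RR$ and $\DD$ into $K$-algebras by $\hbar\mapsto0$. Over these two rings, Prop.~\ref{prop:J} gives:
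\begin{itemize}
\item[(a)] If $G=\wedge L$ has $d=0$, then $QG\cong U(L)$ naturally. So $Q$ is fully faithful on such objects.
\item[(b)] If $G$ is an object over $\DD$ and $QG\cong\ov{QG}\otimes\DD$, then $d=0$. Indeed, the operator \eqref{eq:limit} vanishes.
\end{itemize}

Put $K_n=K/\hbar^n$ and $G_n=G/\hbar^n$. We prove the last two claims for $G_n,G'_n$ by induction on $n$. Faithfulness makes the resulting isomorphisms compatible, so we can then pass to the limit. The case $n=1$ is (a). For the inductive step we use the isomorphism of $K$-algebras
\[
\Lambda:=K_{n+1}\times_{K_n}K_{n+1}\;\cong\;K_{n+1}\times_\RR\DD,\qquad(x,y)\mapsto\bigl(x,\ \ov x+z\,\hbar^{-n}(y-x)\bigr).
\]
A free module over a fibre product is the fibre product of its base changes. So on both the classical and the quantum side, and for both descriptions of $\Lambda$, a morphism over $\Lambda$ is the same as a compatible pair of morphisms.

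Suppose that $f,f'\colon G_{n+1}\to G'_{n+1}$ satisfy $Qf=Qf'$. By induction they agree modulo $\hbar^n$, so $(f,f')$ is a morphism over $\Lambda$. Its base change to $\DD$ is $\ov f+z\,\hbar^{-n}(f'-f)$. As $Q(f,f')=Q(f,f)$, this base change has the same quantization as $\ov f$. By (a) we get $f=f'$.

Now let $\Phi\colon QG_{n+1}\to QG'_{n+1}$ be an isomorphism. By induction it reduces modulo $\hbar^n$ to $Qf_n$, for an isomorphism $f_n$. Glue $G_{n+1}$ and $G'_{n+1}$ along $f_n$ to an object $\widetilde G\in\LB_\pi(\Lambda)$. The pair $(\id,\Phi)$ is an isomorphism $Q(G\otimes_K\Lambda)\to Q\widetilde G$. Its base change to $\DD$ is an isomorphism
\[
Q(\ov G\otimes\DD)\to Q(\widetilde G\otimes_\Lambda\DD)
\]
that reduces to the identity. By (b) and (a), it equals $Qg$ for an isomorphism $g$ that reduces to the identity. In the second description of $\Lambda$, the pair $(\id,g)$ is an isomorphism $G\otimes_K\Lambda\to\widetilde G$ with quantization $(\id,\Phi)$. In the first description it is a pair $(\id,f)$, and $Qf=\Phi$.
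\end{proof}

\subsection{Part III of the proof: dequantization}

Let $V=\Gamma(\wedge A)$ and $V'=\Gamma(\wedge A')$ be the Gerstenhaber algebras of two Lie algebroids. Let $f_0\colon V\to V'$ be a morphism that is the identity on $R$. We first study the complex that controls the deformations of $V$ and $f_0$, up to homotopy and with $V'$ fixed. For $P=V$ or $P=V'$ put
\[
\fc(P)=\bigoplus_{N\ge k\ge1}\Hom(\cC_{k,N}(V),P),
\]
in the notation of \S\ref{app:ginf}. An element of type $(k,N)$ is a multilinear map with $N$ inputs. If it changes degrees by $r$, then its degree in $\fc(P)$ is $r+k+N-2$. By (H3),
\[
\fg=\fc(V)\ltimes\fc(V')[-1]
\]
is a graded Lie algebra, in which the product and bracket of $V$ together with $f_0$ form a Maurer--Cartan element. The bracket with this element is a differential
\[
\partial=\partial_H+\partial_{CE}+f_{0*}.
\]
Here the Harrison differential $\partial_H$ is built from the products. It preserves $k$ and raises $N$ by one. The differential $\partial_{CE}$ is built from the brackets and raises both $k$ and $N$ by one. Up to sign, $f_{0*}\colon\fc(V)\to\fc(V')$ is composition with $f_0$.

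Let $\fs\subset\fg$ consist of the elements with $N=k$ that are killed by $\partial_H$. These are the maps which are derivations in each argument. They form a subcomplex, because $\partial_{CE}+f_{0*}$ preserves $N-k$ and anticommutes with $\partial_H$.

\begin{lemma}\label{lem:vanish}
$H^1(\fg/\fs)=0$.
\end{lemma}
\begin{proof}
Let $\LL_V$ be the Harrison chain complex of the graded commutative $\RR$-algebra $V$, with coefficients in $V$. It is a complex of free graded $V$-modules in homological degrees $q\ge0$. In characteristic zero it represents the cotangent complex \cite{Qu}. For fixed $k$ and up to shifts, the complex $(\fc(P),\partial_H)$ consists of the $V$-linear maps from the $k$-th graded symmetric power of $\LL_V$ to $P$, with $q=N-k$; see \cite{Hi}. Denote its cohomology by $\mathsf h^q_k(P)$. The space $\mathsf h^0_k(P)$ is the corresponding part of $\fs$.

The algebra $V$ is the free graded commutative $R$-algebra on the projective module $\Gamma(A)$. So the transitivity triangle for $\RR\to R\to V$ splits, and gives a homotopy equivalence of complexes of projective modules
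\begin{equation}\label{eq:cot}
\LL_V\simeq(V\otimes_R\LL_R)\oplus(V\otimes_R\Gamma(A)).
\end{equation}
The first summand is generated in internal degree $0$. The second is generated in internal degree $1$ and has $q=0$. Symmetric powers preserve homotopy equivalences in characteristic zero, so we may compute with the right hand side.

For $q\ge1$, a monomial in the $k$-th symmetric power has at least one factor from the first summand. So this part is generated in internal degrees at most $k-1$. Since $P$ is non-negatively graded, a nonzero map to $P$ has $r\ge1-k$. Its degree in $\fc(P)$ is therefore
\[
r+2k+q-2\ \ge\ k+q-1\ \ge\ 1,
\]
with equality throughout only if $k=q=1$ and $r=0$. We conclude that $\bigoplus_{q\ge1}\mathsf h^q_k(P)$ vanishes in degree $0$. In degree $1$ it vanishes for $k>1$, and for $k=1$ it equals $H^1\Hom_R(\LL_R,P^0)$ by \eqref{eq:cot}. As $V^0=V'^0=R$, the map $f_{0*}$ is an isomorphism on this last group.

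Now filter $\fg/\fs$ by $k$. Each graded piece is the shifted cone of a map of complexes which induces
\[
f_{0*}\colon\bigoplus_{q\ge1}\mathsf h^q_k(V)\to\bigoplus_{q\ge1}\mathsf h^q_k(V')
\]
on cohomology. This map is injective in degree $1$, and its target vanishes in degree $0$. So $H^1$ of each piece vanishes. The complex is a direct sum of subcomplexes in which $N$, hence $k$, is bounded in each degree, so the lemma follows.
\end{proof}

\begin{remark}
We have not used that $\LL_R$ is concentrated in degree zero, which is not known to us for the abstract algebra $C^\infty(M)$. For this reason the higher operations in the next proposition need not be differential, or even continuous.
\end{remark}

\begin{prop}\label{prop:strict}
Let $G'\in\LB_\pi$ and $V=\Gamma(\wedge A)$. Let $m$ be a $G_\infty$-structure on $V[[\hbar]]$, and let $\varphi\colon(V[[\hbar]],m)\rsa G'$ be an $\infty$-morphism. Assume that, modulo $\hbar$, the unary operation of $m$ vanishes, its binary operations are those of $V$, and the linear part of $\varphi$ is the identity on $R$.

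Then there are a morphism $f\colon G\to G'$ in $\LB_\pi$ with $\ov G=V$, and an invertible $\infty$-morphism $\theta\colon G\rsa(V[[\hbar]],m)$ whose linear part reduces to the identity, such that $\varphi\circ\theta$ is homotopic to $f$.
\end{prop}
\begin{proof}
Identify $G'$ with $V'[[\hbar]]$ as a graded algebra. The linear part of $\varphi$ reduces to a morphism of Gerstenhaber algebras $f_0\colon V\to V'$. By (H3), the pair $(m,\varphi)$ is a Maurer--Cartan element of a dg Lie algebra $\widehat\fg$. Its elements are formal sums of terms $\hbar^nx$, with $x\in\fg$ of some type $(k,N)$. If $x$ has degree $|x|$ in $\fg$, we give such a term the weight
\[
2n+N-1-|x|\ \text{ for }x\in\fc(V),\qquad 2n+N-|x|\ \text{ for }x\in\fc(V')[-1].
\]
This defines a complete filtration of $\widehat\fg$. The associated graded Lie algebra is $\fg[\hbar]$ with zero differential, because the differential of $G'$ is divisible by $\hbar$. By hypothesis $(m,\varphi)$ has no terms of negative weight, and its part of weight zero is the element that defines $\partial$.

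Call a pair $(m',\varphi')$ \emph{strict} if
\begin{itemize}
\item $m'$ consists of the wedge product, a derivation and a biderivation,
\item $\varphi'$ has only a linear part, which is an algebra morphism equal to the identity on $R[[\hbar]]$.
\end{itemize}
We do not require the Maurer--Cartan equation. The curvature of a strict pair has five components. Three of them measure the failure of $d^2=0$, of the compatibility of $d$ with the bracket, and of the Jacobi identity. The other two measure the failure of $\varphi'$ to preserve $d$ and the bracket. All five have $N=k$ and are derivations in each argument, the last two along $\varphi'$ and with $k\le2$.

Suppose that $(m,\varphi)$ agrees with a strict pair $(m',\varphi')$ in weights less than $w$. This is true for $w=1$. Let $c\in\fg^1[\hbar]$ be the part of weight $w$ of the difference. By the Maurer--Cartan equation for $(m,\varphi)$, the curvature of $(m',\varphi')$ vanishes in weights less than $w$ and equals $-\partial c$ in weight $w$. Thus $\partial c\in\fs[\hbar]$. Lemma~\ref{lem:vanish} gives
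\[
c=\partial x+s,\qquad x\in\fg^0[\hbar],\quad s\in\fs^1[\hbar],
\]
with $x$ and $s$ of weight $w$.

We now simplify $s$. A multiderivation is determined by its values on functions and sections. So for degree reasons $s$ has only the components $s_1,s_2,s_3$ in $\fc(V)$ and $s'_1,s'_2$ in $\fc(V')$, where the index is $k$. Moreover, $s_3$ and $s_2'$ are determined by their values on sections, which are functions and are $R$-multilinear. The restriction of $s'_1$ to $R$ is a vector field. Extend this vector field to a derivation of $V$ using a connection, and extend the bilinear form $s'_2$ to a biderivation with values in $V$. Both extensions lie in $\fs^0[\hbar]$. Absorbing them into $x$, we may assume that $s'_2=0$ and $s'_1|_R=0$.

The component of $\partial s=\partial c$ of type $(3,3)$ in $\fc(V')$ is then $f_{0*}s_3$. It vanishes, because the curvature of a strict pair has no such component. As $f_0$ is the identity on $R$, we get $s_3=0$.

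Add $s_1$ and $s_2$ to $m'$, and add the bundle map $s'_1|_{\Gamma(A)}$ to the bundle map that defines $\varphi'$. This gives a new strict pair, equal to $(m',\varphi')+s$ in weights at most $w$. On the other hand, the gauge transformation $\exp(x)$ changes $(m,\varphi)$ by $-\partial x$ and by terms of higher weight. The two new pairs agree in weights at most $w$.

By completeness, the gauge transformations and the strict pairs converge as $w\to\infty$. So $(m,\varphi)$ is gauge equivalent to a strict Maurer--Cartan element, i.e.\ to a formal Lie bialgebroid $G$ with a morphism $f\colon G\to G'$. Morphisms preserve anchors, so $G\in\LB_\pi$. The gauge group is a semi-direct product. By (H3), its two factors give $\theta$ and the homotopy. The linear part of $\theta$ reduces to the identity, since only terms of positive weight were used.
\end{proof}

\begin{lemma}\label{lem:deq}
Let $\cH$ be a quantum groupoid, $G'\in\LB_\pi$, and $B'$ a brace algebra. Let $u\colon G'\rsa B'$ be a quasi-isomorphism and $\mu\colon C(\cH)\to B'$ a morphism of brace algebras, inducing the same map $R\to H^0(\ov{B'})$. Then there are a morphism $f\colon G\to G'$ in $\LB_\pi$ and a quasi-isomorphism $i\colon G\rsa C(\cH)$, reducing to the identity on $R$, such that $\mu\circ i$ is homotopic to $u\circ f$.
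\end{lemma}
\begin{proof}
By Lemma~\ref{lem:CH} and (H1) there is a quasi-isomorphism $i_0\colon(V[[\hbar]],m)\rsa C(\cH)$, with $m$ as in Prop.~\ref{prop:strict}. By (H2), $u$ has a homotopy inverse $v$. Apply Prop.~\ref{prop:strict} to $\varphi=v\mu i_0$ and put $i=i_0\theta$. Then $\mu i\sim uv\mu i=u\varphi\theta\sim uf$.
\end{proof}

\begin{prop}\label{prop:surj}
For every $\cH\in\QG(S_\pi)$ there is $G\in\LB_\pi$ with an isomorphism $QG\cong\cH$ and a quasi-isomorphism $G\rsa C(\cH)$. Every morphism of $\QG(S_\pi)$ is isomorphic, as an arrow, to $Qf$ for some morphism $f$ of $\LB_\pi$.
\end{prop}
\begin{proof}
For an $\infty$-morphism $u\colon G\rsa\cD(S_\pi)$ that reduces to the identity on $R$, write $J(G,u)$ for $J(\sB(G))$ formed with the structure map corresponding to $u$. Thus $QG=J(G,\Psi_\pi\rho)$.

Apply Lemma~\ref{lem:deq} to $\Psi_\pi\colon\cT_\pi\rsa\cD(S_\pi)$ and $\chi\colon C(\cH)\to\cD(S_\pi)$. The resulting morphism $G\to\cT_\pi$ can only be the anchor. So we get $i\colon G\rsa C(\cH)$ with $\chi i\sim\Psi_\pi\rho$. By Lemma~\ref{lem:homotopy} and Prop.~\ref{prop:J},
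\[
QG\cong J(G,\chi i)\cong J(C(\cH))\cong\cH .
\]

Now let $\Phi\colon\cH\to\cH'$ be a morphism. The previous step, applied to $\cH'$, gives $i'\colon G'\rsa C(\cH')$ with $\chi'i'\sim\Psi_\pi\rho'$. Apply Lemma~\ref{lem:deq} to $i'$ and $C(\Phi)$. We get $f\colon G\to G'$ and $i\colon G\rsa C(\cH)$ with $C(\Phi)i\sim i'f$.

By the naturality in Lemma~\ref{lem:homotopy}, the arrow $Qf$ is isomorphic to
\[
J(G,\chi'i'f)\to J(G',\chi'i')\cong J(C(\cH')).
\]
This is the arrow induced by $i'f\colon G\rsa C(\cH')$. By Lemma~\ref{lem:homotopy} with $B'=C(\cH')$, it is isomorphic to the arrow induced by $C(\Phi)i$. By Prop.~\ref{prop:J} i) and iv), the latter is isomorphic to $\Phi$.
\end{proof}

\subsection{Part IV of the proof: changing the base algebra}

A $K$-algebra automorphism of $R[[\hbar]]$ that reduces to the identity has the form $g=\exp(\xi)$ for a unique $\xi\in\hbar\cT^1[[\hbar]]$. We call it a \emph{formal diffeomorphism}. It acts on $\cT[[\hbar]]$. It transports $G\in\LB_\pi$ to an object $g_*G\in\LB_{g\pi}$, which has the same underlying dg Gerstenhaber algebra and has anchor $g\rho$. Similarly, an isomorphism of star products transports quantum groupoids.

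\begin{lemma}\label{lem:base}
To $\pi$ and $g$ one can attach an isomorphism $\widehat g\colon S_\pi\to S_{g\pi}$, reducing to the identity, such that:
\begin{itemize}
\item[i)] $Q(g_*G)\cong\widehat g_*QG$ for all $G\in\LB_\pi$,
\item[ii)] every isomorphism $S_\pi\to S_{\pi'}$ that reduces to the identity equals $\widehat g$ for some $g$ with $g\pi=\pi'$.
\end{itemize}
\end{lemma}
\begin{proof}
Let $g_t=\exp(t\xi)$. The gauge transform of $\pi$ by the path $g_t$ is a Maurer--Cartan element $\Pi$ of $(\cT\otimes\Omega)[[\hbar]]$. Its image under $\Psi$ is a Maurer--Cartan element of $(\cD(R)\otimes\Omega)[[\hbar]]$. Solving a linear differential equation order by order in $\hbar$, we write this image as the gauge transform of its value at $t=0$ by a unique path $\widehat g_t$ of formal differential operators with $\widehat g_0=\id$. Then $\widehat g:=\widehat g_1$ is an isomorphism $S_\pi\to S_{g\pi}$.

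i) Twist the $\Omega$-linear extension of $\Psi$ by $\Pi$. The path $g_t$ identifies the source of the twisted morphism with $\cT_\pi\otimes\Omega$. By Thm.~\ref{thm:formality}~b), conjugation by $\widehat g_t$ identifies its target with $\cD(S_\pi)\otimes\Omega$. We obtain a homotopy from $\Psi_\pi$ to $\widehat g^{-1}\Psi_{g\pi}\,g$. Compose it with $\rho$ and apply Lemma~\ref{lem:homotopy}.

ii) Let $\vartheta$ be the given isomorphism. Suppose that $\xi$ has been chosen so that $g\pi\equiv\pi'$ and $\widehat g\equiv\vartheta$ modulo $\hbar^n$. For $n=1$ we can take $\xi=0$. Write
\[
\pi'-g\pi\equiv\hbar^n\varpi,\qquad\vartheta\,\widehat g^{-1}\equiv\id+\hbar^n\eta\pmod{\hbar^{n+1}}.
\]
At order $\hbar^n$, the products of $S_{\pi'}$ and $S_{g\pi}$ differ by a cocycle representing $\pm\varpi$. They also differ by $\pm d\eta$, which is symmetric. Taking skew-symmetric parts gives $\varpi=0$. Then the two products agree at this order, so $d\eta=0$ and $\eta$ is a vector field.

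Replace $\xi$ by $\xi+\hbar^n\eta$. Modulo $\hbar^{n+1}$ this leaves $g\pi$ unchanged and adds $\hbar^n\eta$ to $\widehat g$, because the linear part of $\Psi$ is the identity on vector fields. This completes the inductive step, and the successive $\xi$ converge.
\end{proof}

\subsection{Statement of the main theorem}\label{sub:statement}
Combining the four parts, we obtain the following result.

\begin{mdframed}
\begin{thm}\label{thm:main}
Let $M$ be a connected manifold.
\begin{enumerate}
\item For every formal Poisson structure $\pi$, the functor
\[
Q\colon\LB_\pi\to\QG(S_\pi)
\]
is an equivalence of categories, and it preserves classical limits.
\item The map $G\mapsto QG$ is a bijection from the equivalence classes of formal Lie bialgebroids over $M$ to the equivalence classes of quantum groupoids over $M$.
\item For every $G$ there is a $G_\infty$-quasi-isomorphism $G\rsa C(QG)$.
\end{enumerate}
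\end{thm}
\end{mdframed}

\begin{proof}
(1) By Prop.~\ref{prop:iso} the functor is faithful and preserves classical limits. By Prop.~\ref{prop:surj} it is essentially surjective, and every morphism between two of its values is the composite of some $Qf$ with two isomorphisms. These isomorphisms come from $\LB_\pi$ by Prop.~\ref{prop:iso}. So $Q$ is full.

(2) Since $\Psi$ restricts to an $L_\infty$-quasi-isomorphism, every star product is isomorphic to some $S_\pi$ by a map that reduces to the identity \cite{Ko}. Surjectivity therefore follows from (1).

Two objects $G\in\LB_\pi$ and $G'\in\LB_{\pi'}$ are equivalent exactly when $g_*G\cong G'$ for some $g$ with $g\pi=\pi'$. By (1) and Lemma~\ref{lem:base}~i), this holds exactly when $\widehat g_*QG\cong QG'$ for such a $g$. By Lemma~\ref{lem:base}~ii), this means that $QG$ and $QG'$ are equivalent.

(3) Prop.~\ref{prop:surj} gives $G'$ with $QG'\cong QG$ and a quasi-isomorphism $G'\rsa C(QG)$. By (1), $G'\cong G$.
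\end{proof}

\begin{remark}
The functor $Q$ depends on the choices made in Thm.~\ref{thm:formality}. We do not claim that $g\mapsto\widehat g$ respects composition, which is why (2) is stated as a bijection only.
\end{remark}

\part{Examples and applications}

We now apply Thm.~\ref{thm:main}. Parts (1) and (2) are used in \S\ref{sec:ex}, and part (3) in the two sections that follow.

\section{The quantizations of a Lie bialgebroid}\label{sec:ex}

A \emph{quantization} of a Lie bialgebroid $(A,\delta)$ is a quantum groupoid whose classical limit is isomorphic to $(A,\delta)$ over $\id_M$. A \emph{formal deformation} of $(A,\delta)$ is a formal Lie bialgebroid with the same property.

\begin{cor}
The equivalence classes of quantizations of a Lie bialgebroid are in bijection with the equivalence classes of its formal deformations. In particular a quantization exists. It is unique up to equivalence if and only if every formal deformation is equivalent to the constant one, $(\Gamma(\wedge A)[[\hbar]],-\hbar\delta)$.
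\end{cor}
\begin{proof}
The bijection of Thm.~\ref{thm:main} (2) preserves classical limits.
\end{proof}

\begin{ex}[Lie bialgebras]
If $M$ is a point, then $\pi=0$ and $S_\pi=K$. Thm.~\ref{thm:main} (1) is then the equivalence of \cite{EK}, for finite dimensional real Lie algebras.
\end{ex}

\begin{ex}[Foliations]
Let $A\subset TM$ be an involutive subbundle, so that $U(A)$ is the algebra of leafwise differential operators. If $\ov G=\Gamma(\wedge A)$, then the anchor identifies $L$ with an involutive direct summand of $\Gamma(TM)[[\hbar]]$, i.e.\ with a formal deformation of the foliation. The differential of $G$ is the restriction of $[\pi,\cdot\,]$. This operator preserves $\wedge L$ exactly when $\pi\in\wedge^2L$.

Hence the quantum groupoids deforming $U(A)$ are classified by pairs consisting of a formal deformation of the foliation and a formal Poisson structure tangent to it, up to formal diffeomorphism. For $A=TM$ only $\pi$ remains, and there is exactly one such quantum groupoid over each star product, up to isomorphism.
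\end{ex}

\section{Dirac structures and twists}\label{sec:dirac}

A \emph{twist} of a quantum groupoid $\cH$ is an element $\mathcal F\in1\otimes1+\hbar\,\cH\otimes_S\cH$ with
\[
(\Delta\otimes\id)(\mathcal F)\,(\mathcal F\otimes1)=(\id\otimes\Delta)(\mathcal F)\,(1\otimes\mathcal F).
\]
Equivalently, $1\otimes1-\mathcal F$ is a Maurer--Cartan element of the dg Lie algebra $\hbar\,C(\cH)[1]$. The gauge group is $1+\hbar\cH$.

\begin{cor}
Let $\cH=QG$ be any quantum groupoid. There is a bijection between the gauge classes of
\begin{itemize}
\item twists of $\cH$,
\item elements $r\in\hbar G^2$ with $dr+\frac12[r,r]=0$.
\end{itemize}
Moreover, $H^\bullet(C(\cH))\cong H^\bullet(G,d)$ as Gerstenhaber algebras.
\end{cor}
\begin{proof}
The quasi-isomorphism of Thm.~\ref{thm:main} (3) gives the last claim. It restricts to an $L_\infty$-morphism which is a quasi-isomorphism modulo $\hbar$. Such a morphism induces a bijection on gauge classes of Maurer--Cartan elements divisible by $\hbar$ \cite{DR}.
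\end{proof}

For the constant deformation of a Lie bialgebroid $(A,\delta)$, write $r=-\hbar r'$. The equation becomes $\delta r'+\frac12[r',r']=0$. By \cite{LWX}, it says that the graph of $r'$ is a formal Dirac structure in the Courant algebroid $A\oplus A^*$. The corollary was known for $\delta=0$ \cite{Ca}, and twists of Lie bialgebras were quantized in \cite{Ha}.

\section{Actions up to homotopy}\label{sec:actions}

Let $(N,\sigma)$ be a manifold with a formal Poisson structure. An action of a Lie algebroid $A$ on a map $N\to M$ extends to a morphism of Gerstenhaber algebras $\Gamma(\wedge A)\to\Gamma(\wedge TN)$. An action of a formal Lie bialgebroid $G$ is \emph{Poisson} when the corresponding map $G\to\cT_\sigma$ preserves the differentials.

Similarly, an action of $\cH$ by differential operators which makes $S_\sigma$ a module algebra gives a morphism of brace algebras $C(\cH)\to\cD(S_\sigma)$, by the formula of Lemma~\ref{lem:CH}. Following the pattern of \cite[Def.~1.1]{BZ}, we relax both notions.

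\begin{defi}
An \emph{action up to homotopy} of $G$ on $(N,\sigma)$ is an $\infty$-morphism $G\rsa\cT_\sigma$. An \emph{action up to homotopy} of $\cH$ on $S_\sigma$ is an $\infty$-morphism $C(\cH)\rsa\cD(S_\sigma)$.
\end{defi}

After forgetting the products, these are curved $L_\infty$-morphisms into polyvector fields and polydifferential operators. Their zero-th components are given by $\sigma$ and by the star product, which take the place of the homological vector field in \cite{BZ}.

\begin{cor}
There is a bijection between the homotopy classes of actions up to homotopy of $G$ on $(N,\sigma)$ and those of $QG$ on $S_\sigma$. In particular, every Poisson action can be quantized up to homotopy.
\end{cor}
\begin{proof}
By (H2), the quasi-isomorphisms $G\rsa C(QG)$ and $\Psi_\sigma$ are homotopy equivalences. Compose with them and their inverses.
\end{proof}

For Lie algebras, the quantization of Poisson actions up to homotopy was studied by \v Severa \cite{Se}.

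\appendix

\section{Background on homotopy Gerstenhaber algebras}\label{app}

\subsection{Brace algebras}
Let $B$ be a dg associative algebra, not necessarily unital. Its bar construction is the tensor coalgebra $\TT=\bigoplus_{n\ge0}B[1]^{\otimes n}$, with the coderivation $b$ determined by
\[
[x]\mapsto-[dx],\qquad[x|y]\mapsto(-1)^{|x|}[xy].
\]
We call $B$ a \emph{brace algebra}\footnote{These are the homotopy $G$-algebras of \cite{GV}.} if $\TT$ has a product $*$ which makes it a dg bialgebra with unit $[\,]$, such that the component of length one of $[x_1|\cdots|x_p]*[y_1|\cdots|y_q]$ vanishes for $p\ge2$. For $p=1$ this component is written $[x_1\{y_1,\dots,y_q\}]$. The graded commutator of $x\{y\}$ makes $B[1]$ a dg Lie algebra and $H^\bullet(B)$ a Gerstenhaber algebra.

An operad with multiplication gives a brace algebra \cite{GV}. The brace $x\{y_1,\dots,y_q\}$ is the signed sum of the insertions of $y_1,\dots,y_q$, in this order, into $x$. It vanishes when $q$ exceeds the arity of $x$. For the Hochschild complex, our signs are as follows. If $s$ is a $0$-cochain and $x,y$ are $1$-cochains, then
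\begin{equation}\label{eq:hoch}
\begin{gathered}
ds(a)=as-sa,\qquad dx(a,a')=x(aa')-x(a)a'-a\,x(a'),\\
(sx)(a)=s\,x(a),\qquad(xs)(a)=x(a)s,\qquad(xy)(a,a')=-x(a)y(a'),\\
x\{s\}=x(s),\qquad x\{y\}=x\circ y.
\end{gathered}
\end{equation}
Polydifferential operators are understood to have locally bounded order.

\subsection{$G_\infty$-algebras}\label{app:ginf}
For a graded module $V$, let $\cC(V)$ be the cofree conilpotent coalgebra on $V$ over the Koszul dual of the Gerstenhaber operad. Up to shifts, it is the symmetric coalgebra on the cofree Lie coalgebra on $V$. We denote by $\cC_{k,N}(V)$ the span of the products of $k$ Lie words with $N$ letters in total. The degree of such a product is the sum of the degrees of its letters plus $2-k-N$.

A \emph{$G_\infty$-structure} on $V$ is a coderivation of $\cC(V)$ of degree one and square zero. Its components of types $(1,1)$, $(1,2)$ and $(2,2)$ are the differential, the product and the bracket. An \emph{$\infty$-morphism} $V\rsa V'$ is a morphism of dg coalgebras $\cC(V)\to\cC(V')$. It is a quasi-isomorphism if its linear part is one.

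Let $\Omega=\RR[t,dt]$. Two $\infty$-morphisms are \emph{homotopic}, written $\sim$, if they are joined by a finite chain of $\infty$-morphisms $V\rsa V'\otimes\Omega$, evaluated at $t=0,1$. This relation is compatible with composition. We use the following standard facts \cite[\S10.3, \S10.4, \S11.1]{LV}.

\begin{itemize}
\item[(H1)] Every $G_\infty$-algebra $B$ over $K$ is $\infty$-isomorphic to a product $B^{\min}\times B^{c}$. Here $B^{c}$ is a contractible complex with no further operations, and $B^{\min}=H^\bullet(\ov B)[[\hbar]]$. Modulo $\hbar$, the differential of $B^{\min}$ vanishes and its binary operations are the induced ones. The proof over a field uses only a contraction of the underlying complex, and over $K$ this is provided by the splitting recalled in \S\ref{sec:def}.
\item[(H2)] A quasi-isomorphism $u\colon G\rsa B$ has a homotopy inverse if the differential of $G$ vanishes modulo $\hbar$. Indeed, let $\mathrm{pr}$ be the projection to $B^{\min}$. Then $\mathrm{pr}\circ u$ is invertible, and we put $v=(\mathrm{pr}\circ u)^{-1}\circ\mathrm{pr}$. We have $vu=\id$ and $\mathrm{pr}\circ uv=\mathrm{pr}$. Any two $\infty$-morphisms into $B^c$ are homotopic, so $uv\sim\id$.
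\item[(H3)] If $G'$ is a dg Gerstenhaber algebra, then $\Hom(\cC(V),G')[-1]$ is a dg Lie algebra under convolution. The Lie algebra $\Hom(\cC(V),V)$ of coderivations acts on it by precomposition. The Maurer--Cartan elements of the semi-direct product are the pairs consisting of a $G_\infty$-structure on $V$ and an $\infty$-morphism $V\rsa G'$. Gauge transformations from the coderivations act by invertible $\infty$-morphisms. A gauge transformation $\exp(x)$ from the convolution algebra fixes the $G_\infty$-structure, and the path $\exp(tx)$ gives a homotopy between the two $\infty$-morphisms.
\end{itemize}

A Maurer--Cartan element divisible by $\hbar$ can be used to twist a $G_\infty$-algebra. An $\infty$-morphism sends it to a Maurer--Cartan element, and induces an $\infty$-morphism between the twisted algebras \cite[\S6.2]{CV}. For a dg Gerstenhaber algebra, twisting changes only the differential. Brace algebras can be twisted as well \cite[\S6.1]{CV}. In general this creates higher products, but not for the Hochschild cochains of arity at most two that occur in this paper. The Maurer--Cartan elements of $\hbar\,\cD(R)[[\hbar]]$ correspond to star products $S$, and the twisted brace algebra is $\cD(S)$.

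\subsection{Formality and rectification}\label{app:formality}

\begin{thm}[\cite{Ta1,MS,DTT,DW}]\label{thm:formality}
There is a quasi-isomorphism $\psi$ from the operad of $G_\infty$-algebras to the operad of brace algebras, compatible with the product and the bracket on cohomology. Use it to view brace algebras as $G_\infty$-algebras. The underlying $L_\infty$-structure is then the usual dg Lie structure. One can choose $\psi$ such that:
\begin{itemize}
\item[a)] for every manifold there is a quasi-isomorphism $\Psi\colon\cT\rsa\cD(R)$ which induces the Hochschild--Kostant--Rosenberg isomorphism,
\item[b)] passing from brace algebras to $G_\infty$-algebras commutes with twisting.
\end{itemize}
\end{thm}

Here is how the statement is assembled from the literature. The existence of $\psi$ follows from \cite{Ta1,MS}. The claim about the $L_\infty$-structure is in \cite[\S2]{DTT}. Part a) is proved for sheaves in \cite[\S3, \S4]{DTT}. One passes to derived global sections and uses that both sheaves are fine; see also \cite{CV}. By \cite[Thm.~1.1, Cor.~1.2]{DW}, any $\psi$ is homotopic to one that satisfies b). That result concerns the brace operad with higher products, through which $\psi$ factors by cofibrancy. Homotopic maps $\psi$ give $\infty$-isomorphic structures, so a) is not affected.

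There are no Hochschild coboundaries of $R$ in degrees $0$ and $1$. So the linear part of $\Psi$ is the identity on functions and vector fields. The image under $\Psi$ of a formal Poisson structure $\pi$ defines the star product $S_\pi$. By b), twisting $\Psi$ gives a quasi-isomorphism
\[
\Psi_\pi\colon\cT_\pi\rsa\cD(S_\pi)
\]
whose reduction is $\Psi$.

Finally, let $G$ be a $G_\infty$-algebra over a coefficient ring. Its \emph{rectification} $\sB(G)$ is the cobar construction of $\cC(G)$ with respect to $\psi$. That is, it is the free brace algebra on $\cC(G)$, with the twisted differential of \cite[\S11.2]{LV}. It is functorial in $G$ and commutes with change of coefficients. Morphisms of brace algebras $\sB(G)\to B$ correspond naturally to $\infty$-morphisms $G\rsa B$ \cite[\S11.3]{LV}.

The universal $\infty$-morphism $G\rsa\sB(G)$ is a quasi-isomorphism. To see this, filter the reduction of $\sB(G)$ by the number of letters from $\ov G$. Since $\psi$ is a quasi-isomorphism, the pieces with at least two letters are acyclic \cite[\S6.6]{LV}.

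\begin{thebibliography}{99}

\bibitem{BK} A.~Bondal and M.~Kapranov, Enhanced triangulated categories, \emph{Math. USSR-Sb.} 70 (1991).

\bibitem{BZ} O.~Brahic and M.~Zambon, $L_\infty$-actions of Lie algebroids, \emph{Commun. Contemp. Math.} 23 (2021).

\bibitem{Ca} D.~Calaque, Formality for Lie algebroids, \emph{Comm. Math. Phys.} 257 (2005); arXiv:math/0404265.

\bibitem{CV} D.~Calaque and M.~Van den Bergh, Global formality at the $G_\infty$-level, \emph{Mosc. Math. J.} 10 (2010); arXiv:0710.4510.

\bibitem{DR} V.~Dolgushev and C.~Rogers, A version of the Goldman--Millson theorem for filtered $L_\infty$-algebras, \emph{J. Algebra} 430 (2015).

\bibitem{DTT} V.~Dolgushev, D.~Tamarkin and B.~Tsygan, The homotopy Gerstenhaber algebra of Hochschild cochains of a regular algebra is formal, \emph{J. Noncommut. Geom.} 1 (2007); arXiv:math/0605141.

\bibitem{DW} V.~Dolgushev and T.~Willwacher, Operadic twisting -- with an application to Deligne's conjecture, \emph{J. Pure Appl. Algebra} 219 (2015); arXiv:1207.2180.

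\bibitem{EK} P.~Etingof and D.~Kazhdan, Quantization of Lie bialgebras I, II, \emph{Selecta Math.} 2 (1996) and 4 (1998).

\bibitem{GV} M.~Gerstenhaber and A.~Voronov, Homotopy $G$-algebras and moduli space operad, \emph{Internat. Math. Res. Notices} (1995).

\bibitem{GY} G.~Ginot and S.~Yalin, Deformation theory of bialgebras, higher Hochschild cohomology and formality, arXiv:1606.01504.

\bibitem{Ha} G.~Halbout, Formality theorem for Lie bialgebras and quantization of twists and coboundary $r$-matrices, \emph{Adv. Math.} 207 (2006); section numbers refer to arXiv:math/0506487.

\bibitem{Hi} V.~Hinich, Tamarkin's proof of Kontsevich formality theorem, \emph{Forum Math.} 15 (2003).

\bibitem{Ko} M.~Kontsevich, Deformation quantization of Poisson manifolds, \emph{Lett. Math. Phys.} 66 (2003).

\bibitem{KS} Y.~Kosmann-Schwarzbach, Exact Gerstenhaber algebras and Lie bialgebroids, \emph{Acta Appl. Math.} 41 (1995).

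\bibitem{Kw} N.~Kowalzig, Batalin--Vilkovisky algebra structures on (Co)Tor and Poisson bialgebroids, \emph{J. Pure Appl. Algebra} 219 (2015).

\bibitem{LWX} Z.-J.~Liu, A.~Weinstein and P.~Xu, Manin triples for Lie bialgebroids, \emph{J. Differential Geom.} 45 (1997).

\bibitem{LV} J.-L.~Loday and B.~Vallette, \emph{Algebraic operads}, Grundlehren Math. Wiss. 346, Springer, 2012.

\bibitem{MX} K.~Mackenzie and P.~Xu, Lie bialgebroids and Poisson groupoids, \emph{Duke Math. J.} 73 (1994).

\bibitem{Mo} K.~Morand, A note on multi-oriented graph complexes and deformation quantization of Lie bialgebroids, \emph{SIGMA} 18 (2022); arXiv:2102.07593.

\bibitem{Hai} Ph\`ung H\^o Hai, Tannaka--Krein duality for Hopf algebroids, \emph{Israel J. Math.} 167 (2008).

\bibitem{Qu} D.~Quillen, On the (co-)homology of commutative rings, \emph{Proc. Sympos. Pure Math.} 17 (1970).

\bibitem{Ri} G.~Rinehart, Differential forms on general commutative algebras, \emph{Trans. Amer. Math. Soc.} 108 (1963).

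\bibitem{Sa} P.~Safronov, Poisson--Lie structures as shifted Poisson structures, \emph{Adv. Math.} 381 (2021).

\bibitem{Sc} M.~Schlessinger, Functors of Artin rings, \emph{Trans. Amer. Math. Soc.} 130 (1968).

\bibitem{Se} P.~\v Severa, Poisson actions up to homotopy and their quantization, \emph{Lett. Math. Phys.} 77 (2006); arXiv:math/0601331.

\bibitem{Ta1} D.~Tamarkin, Formality of chain operad of little discs, \emph{Lett. Math. Phys.} 66 (2003).

\bibitem{Ta2} D.~Tamarkin, Quantization of Lie bialgebras via the formality of the operad of little disks, \emph{Geom. Funct. Anal.} 17 (2007).

\bibitem{Xu} P.~Xu, Quantum groupoids, \emph{Comm. Math. Phys.} 216 (2001).

\end{thebibliography}

\end{document}
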